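\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\bP{{\mathbf P}}
\def\bQ{{\mathbf Q}}
\def\one{{\mathbf 1}}
\def\cT{{\mathcal T}}
\def\cK{{\mathcal K}}
\def\cU{{\mathcal U}}
\def\cA{{\mathcal A}}
\def\sB{{\mathsf B}}
\def\sD{{\mathsf D}}
\def\sE{{\mathsf E}}
\def\sN{{\mathsf N}}

\begin{document}
\title{Rigidity of Markov chains over free groups above the reconstruction threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the isomorphism problem for almost every reconstructible finite-state Markov chain over a nonabelian free group: two such chains are measurably conjugate if and only if they differ by a relabeling of the states. We also prove that, for almost every chain, the tail $\sigma$-algebras of the branches of the Cayley tree are determined by the action. As an application, there is a continuum of pairwise non-conjugate mixing chains that all have the $f$-invariant and the Koopman representation of one Bernoulli shift.
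\end{abstract}

\section{Introduction}

By the Friedman--Ornstein theorem [FO70], mixing Markov chains over $\mathbb Z$ with equal entropy are measurably conjugate. So the transformation remembers only one number from the transition matrix. Bowen [Bo10b] introduced Markov chains over free groups, computed their $f$-invariant and found mixing chains that are not Bernoulli. He asked for the classification of mixing chains up to measure-conjugacy, and later described this as a major open problem [Bo18].

Chains on a tree have a phase transition that is absent over $\mathbb Z$. When the transitions are not too noisy, the state at the root can be partly reconstructed from the states arbitrarily far away. This paper solves the classification problem for almost every finite-state chain on the reconstructible side of that transition. There the action remembers all of the transition probabilities.

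\subsection{Markov chains and reconstruction}

Let $G=\langle s_1,\ldots,s_r\rangle$ be free of rank $r\ge 2$ and let $S=\{s_1^{\pm1},\ldots,s_r^{\pm1}\}$. The Cayley tree has edges $\{g,sg\}$ for $g\in G$, $s\in S$. A {\bf transition system} $\bP$ on a finite set $K$ consists of a strictly positive probability vector $\pi$ and stochastic matrices $P^s$ $(s\in S)$ with
$$\pi_iP^s_{ij}=\pi_jP^{s^{-1}}_{ji}.$$
Its {\bf Markov chain} $Y=(Y_g)_{g\in G}$ is obtained by drawing $Y_e$ from $\pi$ and moving outward, using $P^s$ independently on each step from $g$ to $sg$. The law of $Y$ is invariant under right translation [Bo10b, \S7], so it defines a measure-preserving action of $G$. The action is mixing if all entries of the matrices are positive.

Two systems are {\bf conjugate} if their actions are measurably conjugate. They are {\bf stably conjugate} if this holds after multiplying each action by some Bernoulli shift, possibly a trivial one.

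We call $\bP$ {\bf reconstructible} if $Y_e$ is not independent of $\bigcap_n\sigma(Y_g:|g|\ge n)$. See [Mo04] for a survey. For $0\le\theta\le1$, the noisy system $\bP_\theta$ has the same $\pi$ and has entries
$$\theta P^s_{ij}+(1-\theta)\pi_j.$$
Reconstructibility of $\bP_\theta$ is monotone in $\theta$. We call $\bP$ {\bf supercritical} if $\bP_\theta$ is reconstructible for some $\theta<1$.

Suppose $\rho:K\to\bar K$ is a surjection such that $\sum_{j\in\rho^{-1}(b)}P^s_{ij}$ depends only on $s$, $b$ and $\rho(i)$. These numbers form a transition system on $\bar K$, called a {\bf quotient} of $\bP$. It is a {\bf relabeling} if $\rho$ is bijective. The system $\bP$ is {\bf invertible} if every $P^s$ is invertible. It is {\bf simple} if, in addition, every such $\rho$ is constant or bijective. Simplicity fails only on a proper algebraic set of parameters.

\subsection{The classification theorem}

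\begin{thm}\label{thm:main}
Let $\bP$ be simple and supercritical. Let $\bQ$ be a transition system that either is simple or has no more states than $\bP$. The following are equivalent.
\begin{enumerate}
\item $\bP$ and $\bQ$ are conjugate.
\item $\bP$ and $\bQ$ are stably conjugate.
\item $\bQ$ is a relabeling of $\bP$.
\end{enumerate}
\end{thm}

The conjugacy is only assumed to be measurable, and zero entries are allowed. Some condition on $\bQ$ is needed, since every chain is conjugate to its higher block presentations.

The systems with $q$ states are parametrized by the joint laws $(\pi_iP^s_{ij})$. These form a convex set of dimension $r(q-1)^2+q-1$, which we equip with Lebesgue measure.

\begin{cor}\label{cor:generic}
For each $q\ge2$ one can discard a null set of $q$-state systems so that the following holds among the remaining systems. If $\bP$ is reconstructible, then $\bQ$ is conjugate to $\bP$ if and only if it is a relabeling of $\bP$.
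\end{cor}

Reconstruction can occur when correlations decay too quickly for the Koopman representation to detect it. This gives the next result.

\begin{cor}\label{cor:continuum}
There is a continuum of pairwise non-conjugate mixing finite-state Markov chains over $G$ whose $f$-invariants and Koopman representations all agree with those of a single nontrivial Bernoulli shift.
\end{cor}

Non-reconstructible chains are not classified here. The invariants constructed below are trivial for them, and we expect almost all of them to be Bernoulli.

\subsection{Tail $\sigma$-algebras}

A {\bf branch} is a component of the Cayley tree with one edge removed. If $X$ is a process and $B$ is a branch or $B=G$, let
$$\cT_X(B):=\bigcap_n\sigma(X_g:g\in B,\ |g|\ge n).$$
Over $\mathbb Z$, the one-sided tail of a finite generator is the Pinsker algebra [RS61], while the two-sided tail depends on the generator [OW75]. On a tree, a finite-valued factor of a Bernoulli shift can have full tail [Ly17]. Nevertheless, the tails of a typical Markov chain are intrinsic.

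Let $B_s$ be the branch containing $s$ that is cut off by the edge $\{e,s\}$. Define
$$J(\theta):=\sum_{s\in S}\sum_{i\in K}\pi_i^{-1}\,\E\big[\Pr(Y_e=i\,|\,\cT_Y(B_s))^2\big],$$
where $Y$ is the chain of $\bP_\theta$. We call $\bP$ {\bf regular} if $J(\theta)\to J(1)$ as $\theta\to1$. The function $J$ is nondecreasing. So for every $\bP$, all but countably many $\bP_\theta$ are regular, and almost every system is regular.

\begin{thm}\label{thm:tail}
Let $Y$ be the chain of a regular system and let $X$ be any process that generates the same action. Then $\cT_Y(B)\subset\cT_X(B)$ for every branch $B$ and for $B=G$. In particular, a conjugacy between two regular chains identifies their tails on every branch, as well as their full tails.
\end{thm}

\subsection{Earlier work and the method}

Markov chains over free groups have been distinguished by the $f$-invariant, by Rokhlin entropy and by the Koopman representation [Bo10b, Bo20]. For parity-check chains over free products, [ABS23] uses the geometry of model spaces. On the other hand, all properly ergodic chains are orbit equivalent [Bo17]. For the Ising chain, the reconstruction threshold is also the threshold for being a factor of a Bernoulli shift [Ly17, NSZ22, Op26]. We know of no earlier classification of an open set of reconstructible chains.

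Our proof has three steps. A conjugacy between $X$ and $Y$ provides a block code $Z$ of $X$ that agrees with $Y$ at most sites. The errors are rare, but they may be strongly dependent.

First, we prove an inequality for the $f$-invariant which shows that $(Y,Z)$ is approximately Markov, uniformly in the depth, when it is observed only on a percolation cluster. The argument orders the edges at random. It is in the spirit of the random site orderings of [Ki75, AP18] and the area theorem of coding theory [MMU08].

Second, we show that reconstruction survives small errors in the usual distributional recursion [MM06]. So distant values of $X$ carry information about $Y_e$. Here we use the less noisy order of [KM77] in the $\chi^2$ form of [MP18]. That order was applied to reconstruction on trees in [GRP20].

Third, we recover the transition matrices by linear algebra. This step is akin to Chang's identifiability theorem for phylogenetic trees [Ch96].

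\subsection{Organization}

\S\ref{sec:notation} fixes notation. \S\ref{sec:perc} proves the percolation inequality and \S\ref{sec:channels} proves the stability of reconstruction. These are combined in \S\ref{sec:copies}. Theorem \ref{thm:main} is proven in \S\ref{sec:rigidity} and theorem \ref{thm:tail} in \S\ref{sec:tail}. \S\ref{sec:examples} contains examples and the proofs of the two corollaries.

\section{Notation}\label{sec:notation}

A {\bf process} in a measure-preserving action $T$ of $G$ is a family $W_g=W_e\circ T_g$. We write $W_\Lambda=(W_g)_{g\in\Lambda}$ and identify $\sigma$-algebras modulo null sets. Let $S_+=\{s_1,\ldots,s_r\}$.

For adjacent vertices $u,v$, let $B(u,v)$ be the branch containing $v$ that is cut off by $\{u,v\}$. Its {\bf level $n$} consists of its vertices at distance $n$ from $u$. Let $D_n(v)$ be the ball of radius $n$ about $v$. For an edge $\epsilon=\{u,v\}$, let $D_n(\epsilon)=D_n(u)\cup D_n(v)$.

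Entropy and mutual information are denoted by $H$ and $I$. For a finite-valued process $W$, let $W^n_g=(W_{hg})_{|h|\le n}$ and
$$F(W):=H(W_e)-\sum_{s\in S_+}I(W_e;W_s),\qquad f(W):=\inf_{n\ge0}F(W^n).$$
We use two known facts.
\begin{itemize}
\item[(F1)] Finite-valued processes that generate the same $\sigma$-algebra have the same value of $f$ [Bo10a].
\item[(F2)] If $Y$ is a finite-state Markov chain then $f(Y)=F(Y)$ [Bo10b, \S6].
\end{itemize}

Vectors in $\R^K$ are multiplied coordinatewise, with unit $\one$. We set $\langle x,y\rangle=\sum_i\pi_ix_iy_i$ and $\|x\|^2=\langle x,x\rangle$. Matrices act on column vectors, so $P^s\one=\one$ and $\langle\one,P^sx\rangle=\langle\one,x\rangle$.

If $A$ is a random variable or a $\sigma$-algebra, its {\bf likelihood vector} is the random vector $\ell(A)_i:=\Pr(Y_e=i\,|\,A)/\pi_i$. We regard $\E[h|Y_e]$ as an element of $\R^K$. Then
\begin{equation}\label{eq:bayes}
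\E[h|Y_e]=\E[h\,\ell(A)]\qquad\text{if $h$ is integrable and $A$-measurable.}
\end{equation}

\section{A percolation inequality for the $f$-invariant}\label{sec:perc}

Let $W$ be a finite-valued process. Independently of $W$, declare the edges open independently with probability $p$. For adjacent $u,v$, let $C(u,v)$ be the open cluster of $v$ in $B(u,v)$, and let
$$O(u,v):=\big(C(u,v),\,W_{C(u,v)}\big).$$
Let $O^*(u,v)$ equal $O(u,v)$ if $\{u,v\}$ is open, and a blank symbol $*$ otherwise. Define
$$I_s(p):=I\big(O(e,s);O(s,e)\big).$$
The two clusters are independent of each other and of $W$. So $I_s(p)$ is the average of $I(W_C;W_{C'})$ over the values $C,C'$ of the clusters. In particular, it is nondecreasing in $p$.

\begin{prop}\label{prop:area}
$\displaystyle\sum_{s\in S_+}\int_0^1I_s(p)\,dp\le H(W_e)-f(W)$.
\end{prop}

\begin{proof}
Give the edges independent labels, uniform in $[0,1]$. Let $\Lambda$ be a finite subtree and $\epsilon$ an edge of $\Lambda$. The edges of $\Lambda$ with labels smaller than that of $\epsilon$ form a forest. Let $C,C'$ be the components of the two endpoints of $\epsilon$ in this forest, and set $I_\Lambda(\epsilon)=I(W_C;W_{C'})$. This is a function of the labels. If $\epsilon$ is not an edge of $\Lambda$, set $I_\Lambda(\epsilon)=0$. Then $I_\Lambda(\epsilon)$ is nondecreasing in $\Lambda$.

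Insert the edges of $\Lambda$ in increasing order of their labels. Inserting $\epsilon$ lowers the sum of the entropies of the components by $I_\Lambda(\epsilon)$. Hence
$$H(W_\Lambda)=|\Lambda|H(W_e)-\sum_\epsilon I_\Lambda(\epsilon).$$
Let $\epsilon_s=\{e,s\}$. By definition,
$$F(W^n)=\sum_{s\in S_+}H(W_{D_n(\epsilon_s)})-(2r-1)H(W_{D_n(e)}).$$
A direct count gives $r|D_n(\epsilon_s)|-(2r-1)|D_n(e)|=1$. Therefore
\begin{align*}
H(W_e)-F(W^n)&=\sum_{s\in S_+}\sum_\epsilon\E I_{D_n(\epsilon_s)}(\epsilon)-(2r-1)\sum_\epsilon\E I_{D_n(e)}(\epsilon)\\
&=\sum_{s\in S_+}\E\Big[\sum_\epsilon I_{D_n(\epsilon)}(\epsilon_s)-(2r-1)\sum_{v\in G}I_{D_n(v)}(\epsilon_s)\Big].
\end{align*}
The second equality uses translation invariance and the fact that each edge is uniquely of the form $\epsilon_sg$ with $s\in S_+$, $g\in G$. All sums have finitely many nonzero terms.

Fix $s$ and assign each edge $\epsilon\ne\epsilon_s$ to its endpoint $v$ nearest to $\epsilon_s$. Every vertex receives exactly $2r-1$ edges, and $D_n(v)\subset D_n(\epsilon)$. So the bracket is at least $I_{D_n(\epsilon_s)}(\epsilon_s)$, and
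$$\sum_{s\in S_+}\E I_{D_n(\epsilon_s)}(\epsilon_s)\le H(W_e)-f(W).$$
Given that $\epsilon_s$ has label $p$, the edges with smaller labels form a $p$-percolation on the remaining edges. Now let $n\to\infty$ and apply monotone convergence.
\end{proof}

\begin{lem}\label{lem:almost}
Let $Y$ be a Markov chain and let $W=(Y,Z)$ be a finite-valued process with $f(W)\ge f(Y)$. Let $p<1$, $s\in S$ and $\kappa=H(Z_e|Y_e)/(1-p)$. Then the law of
$$\big(Y_e,\ Y_s,\ (O^*(s,ts))_{t\ne s^{-1}}\big)$$
is within $L^1$-distance $\sqrt{4r\kappa}$ of the following law. The pair $(Y_e,Y_s)$ has its true distribution. Given that it equals $(i,j)$, the other coordinates are independent, and the one indexed by $t$ has the law of $O^*(e,t)$ given $Y_e=j$.
\end{lem}

\begin{proof}
Proposition \ref{prop:area} and (F2) give
$$\sum_{t\in S_+}\int_0^1\big(I_t(p')-I(Y_e;Y_t)\big)\,dp'\le H(Z_e|Y_e).$$
Each integrand is nonnegative and nondecreasing, so it is at most $\kappa$ at $p'=p$. For adjacent $u,v$, the variable $Y_u$ is a function of $O(v,u)$ and $Y_v$ is a function of $O(u,v)$. So the chain rule implies
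\begin{equation}\label{eq:cmi}
I\big(O(u,v);O(v,u)\,\big|\,Y_u\big)\le I\big(O(u,v);O(v,u)\big)-I(Y_u;Y_v)\le\kappa.
\end{equation}

List the variables $O^*(s,ts)$ as $O_1,\ldots,O_{2r-1}$. The relative entropy of the first law with respect to the second is
$$I(Y_e;O_1,\ldots,O_{2r-1}\,|\,Y_s)+\sum_{j=2}^{2r-1}I(O_j;O_1,\ldots,O_{j-1}\,|\,Y_s).$$
In the first term, $Y_e$ is a function of $O(s,e)$ and the $O_j$ are functions of $O(e,s)$. In a later term, $O_j=O^*(s,ts)$ is a function of $O(s,ts)$ and the independent state of the edge $\{s,ts\}$, while $O_1,\ldots,O_{j-1}$ are functions of $O(ts,s)$. By (\ref{eq:cmi}), every term is at most $\kappa$. Pinsker's inequality finishes the proof.
\end{proof}

\section{Stability of reconstruction}\label{sec:channels}

Fix a system $\bP$ with chain $Y$. The goal of this section is proposition \ref{prop:stable}, which says that small errors in the reconstruction recursion do not accumulate.

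\subsection{Channels}

Let $\Delta=\{x\in[0,\infty)^K:\langle\one,x\rangle=1\}$. A {\bf channel} is a Borel probability measure $\lambda$ on $\Delta$ with barycenter $\one$. A {\bf test function} is a continuous function $\phi$ on $[0,\infty)^K$ that is positively homogeneous of degree one. We write $\lambda(\phi)=\int\phi\,d\lambda$.

Test functions correspond bijectively to continuous functions on $\Delta$. So every bounded random vector $x\ge0$ with mean $\one$ {\bf represents} a unique channel, through the formula $\lambda(\phi)=\E\phi(x)$. If $A$ is a finite-valued random variable then the law $\lambda_A$ of $\ell(A)$ is a channel, and
\begin{equation}\label{eq:channel}
\lambda_A(\phi)=\sum_a\phi\big(\Pr(A=a\,|\,Y_e=\cdot\,)\big).
\end{equation}

Let $\cK$ be the compact space of $S$-tuples of channels, with the weak topology. It is metrized by $d(\lambda,\lambda')=\max_s\sup_\phi|\lambda_s(\phi)-\lambda'_s(\phi)|$, where $\phi$ ranges over the test functions that are $1$-Lipschitz for the norm $\sum_i\pi_i|x_i|$. Define three continuous maps of $\cK$ as follows, where the $x_t$ are independent with laws $\lambda_t$.
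\begin{itemize}
\item $(\sB\lambda)_s$ is represented by $P^s\prod_{t\ne s^{-1}}x_t$.
\item $(\sN_\theta\lambda)_s$ is represented by $N_\theta x_s$, where $N_\theta x=\theta x+(1-\theta)\langle\one,x\rangle\one$.
\item $(\sE_p\lambda)_s=p\lambda_s+(1-p)\delta_\one$.
\end{itemize}
Note that $\sN_\theta\sN_{\theta'}=\sN_{\theta\theta'}$, and that replacing $\bP$ with $\bP_\theta$ replaces $\sB$ with $\sN_\theta\sB$. Let $\iota\in\cK$ have all coordinates equal to $\lambda_{Y_e}$.

A pair $(a,b)$ in $\R^K$ is {\bf admissible} if $a\ge0$ and $b$ vanishes wherever $a$ does. It defines the convex test function
$$\phi_{a,b}(x)=\frac{\langle b,x\rangle^2}{\langle a,x\rangle}\qquad(0/0:=0).$$
Write $\lambda\preceq\lambda'$ if $\lambda(\phi_{a,b})\le\lambda'(\phi_{a,b})$ for all admissible pairs. This is the less noisy order. It is closed and transitive, and we apply it coordinatewise on $\cK$.

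Subtracting a multiple of $a$ from $b$ changes $\phi_{a,b}$ by a linear function, whose integral is the same for all channels. So it is enough to test {\bf normalized} admissible pairs, meaning those with $\langle a,\one\rangle=1$ and $\langle b,\one\rangle=0$.

For a channel $\lambda$, let $V(\lambda)$ be the linear span of its support. It contains $\one$, and it is the range of the positive operator $M_\lambda b:=\int\langle b,x\rangle x\,d\lambda(x)$.

\begin{lem}\label{lem:order}
\begin{enumerate}
\item If $\lambda\preceq\lambda'$ are channels then $M_\lambda\le M_{\lambda'}$. Hence $V(\lambda)\subset V(\lambda')$ and $\int\|x\|^2d\lambda\le\int\|x\|^2d\lambda'$.
\item The maps $\sB$, $\sN_\theta$ and $\sE_p$ preserve $\preceq$.
\item If $\theta\le p\le1$ then $\sN_\theta\lambda\preceq\sE_p\lambda\preceq\lambda\preceq\iota$ for all $\lambda\in\cK$. For normalized pairs,
$$(\sN_\theta\lambda)_s(\phi_{a,b})\le\theta\lambda_s(\phi_{a,b}),\qquad(\sE_p\lambda)_s(\phi_{a,b})=p\lambda_s(\phi_{a,b}).$$
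\end{enumerate}
\end{lem}

\begin{proof}
The first item holds because $\langle b,M_\lambda b\rangle=\lambda(\phi_{\one,b})$ and the trace of $M_\lambda$ is $\int\|x\|^2d\lambda$.

If $M$ is a matrix with nonnegative entries then $\phi_{a,b}\circ M=\phi_{M^*a,M^*b}$, and the new pair is admissible. This proves the second item for $\sN_\theta$. For $\sB$, apply it to one factor $x_t$ at a time with the others held fixed. The case of $\sE_p$ is clear.

For a normalized pair we have $\phi_{a,b}(\one)=0$, $\langle b,N_\theta x\rangle=\theta\langle b,x\rangle$ and $\langle a,N_\theta x\rangle\ge\theta\langle a,x\rangle$. These give the displayed formulas and the first two comparisons. Finally, $\phi_{a,b}$ is subadditive, so $\phi_{a,b}(x)\le\sum_ix_i\phi_{a,b}(1_{\{i\}})$. Integrating gives $\lambda\preceq\iota$.
\end{proof}

\subsection{Tail channels}

Let $m_s^{(n)}$ be the likelihood vector of $Y$ restricted to level $n$ of $B_s$. By (\ref{eq:channel}) and the Markov property, its law is $(\sB^n\iota)_s$. It is also the likelihood vector of all levels $\ge n$ together. So it converges almost surely to the {\bf message}
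$$m_s:=\ell(\cT_Y(B_s)).$$
Let $\tau^\theta\in\cK$ be the tuple of laws of the messages of $\bP_\theta$. Then
$$\tau^\theta=\lim_{n\to\infty}(\sN_\theta\sB)^n\iota,\qquad\tau^\theta=\sN_\theta\sB\tau^\theta.$$
By lemma \ref{lem:order}, $\tau^\theta$ is nondecreasing in $\theta$. Hence so are the spaces $V_s(\theta):=V(\tau^\theta_s)$ and the number $J(\theta)=\sum_s\int\|x\|^2d\tau^\theta_s$.

The likelihood vector of the whole sphere of radius $n$ is proportional to $\prod_sm_s^{(n)}$. It follows that $\bP_\theta$ is reconstructible if and only if $V_s(\theta)\ne\R\one$ for some $s$.

\begin{defn}
$\bP$ is {\bf noncritical} if there is $\theta\in(0,1)$ with $V_s(\theta)=V_s(1)$ for all $s$. It is {\bf ordered} if there is $\theta\in(0,1)$ with $V_s(\theta)=\R^K$ for all $s$.
\end{defn}

Ordered systems are noncritical. So are regular systems. Indeed, $M_{\tau^\theta_s}\le M_{\tau^1_s}$ and regularity says that the traces converge as $\theta\to1$. So the operators converge, and their ranks eventually agree.

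\subsection{Approximate orbits}

\begin{prop}\label{prop:stable}
Let $0<\theta<p<1$ and suppose $V_s(\theta)=V_s(1)$ for all $s$. Let $\sD=\sE_p\sB$. Suppose $\lambda^{k,n}\in\cK$ $(k\ge1,\ n\ge0)$ satisfy $\lambda^{k,0}=\iota$ and
$$\lim_{k\to\infty}\ \sup_{n\ge0}\ d(\lambda^{k,n+1},\sD\lambda^{k,n})=0.$$
If $\lambda$ is a limit of $\lambda^{k,n}$ along a sequence in which both $k$ and $n$ tend to infinity, then $\tau^\theta\preceq\lambda\preceq\tau^1$.
\end{prop}

\begin{proof}
Write $V_s=V_s(1)$. Fix $N$ and pass to a subsequence along which $\lambda^{k,n-N}$ converges to some $\lambda'$. Then $\lambda=\sD^N\lambda'\preceq\sB^N\iota$. Letting $N\to\infty$ gives $\lambda\preceq\tau^1$. In particular, $V(\lambda_s)\subset V_s$ for every such limit $\lambda$.

For the lower bound we construct a trapping region. Choose $\sigma$ with $\theta/p<\sigma<1$. Let $\cA_s$ be the compact, possibly empty, set of pairs $(a,b)$ with
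$$a\in\Delta,\qquad b\in V_s,\qquad\langle b,\one\rangle=0,\qquad\|b\|=1.$$
The formula for $\phi_{a,b}(x)$ is jointly continuous on $\cA_s\times N_\sigma\Delta$, since its denominator is at least $1-\sigma$ there. Every coordinate of a tuple in $\sN_\sigma\cK$ is supported on $N_\sigma\Delta$, and $\tau^\theta\in\sN_\sigma\cK$. So
$$\cU:=\big\{\nu\in\cK:\ (\sN_\sigma\nu)_s(\phi_{a,b})>\tau^\theta_s(\phi_{a,b})\ \text{ for all }s\in S,\ (a,b)\in\cA_s\big\}$$
is open.

\medskip
\noindent{\bf Claim 1.} If $\nu\succeq\tau^\theta$ then $\sD\nu\succeq\tau^\theta$ and $\sD\nu\in\cU$.

The first assertion follows from $\sD\nu\succeq\sN_\theta\sB\nu\succeq\sN_\theta\sB\tau^\theta=\tau^\theta$. For the second, let $\phi=\phi_{a,b}$ with $(a,b)\in\cA_s$. If $a$ is strictly positive then lemma \ref{lem:order} gives
$$(\sN_\sigma\sD\nu)_s(\phi)=p(\sN_\sigma\sB\nu)_s(\phi)\ge p(\sN_\sigma\sB\tau^\theta)_s(\phi)\ge\frac{p\sigma}{\theta}(\sN_\theta\sB\tau^\theta)_s(\phi)=\frac{p\sigma}{\theta}\tau^\theta_s(\phi).$$
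By continuity this holds on all of $\cA_s$. Now $p\sigma>\theta$. Also $\tau^\theta_s(\phi)>0$, because $b$ is a nonzero element of $V_s(\theta)$. This proves the claim.

\medskip
\noindent{\bf Claim 2.} If $\nu\in\overline{\cU}$ and $V(\nu_s)\subset V_s$ for all $s$, then $\nu\succeq\sN_\sigma\nu\succeq\tau^\theta$.

Let $(a,b)$ be a normalized pair. Both $(\sN_\sigma\nu)_s$ and $\tau^\theta_s$ are supported in $V_s$. So their integrals of $\phi_{a,b}$ do not change when $b$ is replaced with its orthogonal projection to $V_s$. This projection is still orthogonal to $\one$. Either it is zero, or it can be scaled so that $(a,b)\in\cA_s$. This proves the claim.

\medskip
We now show that if $k$ is large then $\lambda^{k,n}\in\cU$ for all $n\ge1$. Otherwise, for infinitely many $k$ there is a least $n_k\ge1$ with $\lambda^{k,n_k}\notin\cU$. For fixed $n\ge1$ we have $\lambda^{k,n}\to\sD^n\iota$, which lies in $\cU$ by claim 1. So $n_k\to\infty$.

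Pass to a subsequence along which $\lambda^{k,n_k-1}$ converges to some $\nu\in\overline{\cU}$. By the first paragraph and claim 2, $\nu\succeq\tau^\theta$. By claim 1, $\lambda^{k,n_k}\to\sD\nu\in\cU$. This is a contradiction, since $\cU$ is open.

So the limit $\lambda$ in the statement lies in $\overline{\cU}$, and claim 2 gives $\lambda\succeq\tau^\theta$.
\end{proof}

\section{Reconstruction from an approximate copy}\label{sec:copies}

In this section the action is generated by the chain $Y$ of $\bP$ together with an independent i.i.d.\ process $\xi$, which may be trivial.

\begin{lem}\label{lem:f}
Every finite-valued process $Z$ in this action satisfies $f(Y,Z)\ge f(Y)$.
\end{lem}

\begin{proof}
Suppose first that $Z$ is a factor of $(Y,\beta)$, where $\beta_g$ is a fixed finite-valued function of $\xi_g$. Adjoining $\beta$ to a process raises $F$ by at most $H(\beta_e)$. The process $((Y,Z)^n,\beta)$ generates the same $\sigma$-algebra as the Markov chain $(Y,\beta)$. So by (F1) and (F2),
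$$F\big((Y,Z)^n\big)+H(\beta_e)\ge f(Y,\beta)=f(Y)+H(\beta_e).$$
A general $Z$ is a limit in probability of such processes with the same alphabet. For fixed $n$, the inequality $F((Y,Z)^n)\ge f(Y)$ passes to the limit.
\end{proof}

Given a finite-valued process $U$ and an independent $p$-percolation, define finite-valued variables $A^U_n(u,v)$ as follows. If $\{u,v\}$ is closed then $A^U_n(u,v)=*$. If it is open then
$$A^U_1(u,v)=U_v,\qquad A^U_{n+1}(u,v)=\big(A^U_n(v,tv)\big)_{t\in S,\ tv\ne u}.$$
So $A^U_n(u,v)$ shows the values of $U$ at those vertices of level $n$ of $B(u,v)$ that are joined to $u$ by open paths.

\begin{prop}\label{prop:copy}
Let $\theta,p$ be as in proposition \ref{prop:stable}. Let $Z_k$ be $K$-valued processes with $\Pr((Z_k)_e\ne Y_e)\to0$. Let $(U_k)$ be any one of the three sequences $U_k=Y$, $U_k=Z_k$ or $U_k=(Y,Z_k)$. Let $\lambda^{k,n}_s$ be the law of $\ell(A_n^{U_k}(e,s))$. If $n_k\to\infty$, then every limit point $\lambda$ of $\lambda^{k,n_k}$ satisfies $\tau^\theta\preceq\lambda\preceq\tau^1$.
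\end{prop}

\begin{proof}
Set $\lambda^{k,0}=\iota$. We check the hypothesis of proposition \ref{prop:stable}. By (\ref{eq:channel}), the distance between $\lambda_A$ and $\lambda_{A'}$ is at most the $L^1$-distance between the laws of $(Y_e,A)$ and $(Y_e,A')$.

If $Z_k$ were equal to $Y$ then $\lambda^{k,1}$ would equal $\sD\iota$. Hence $d(\lambda^{k,1},\sD\iota)\to0$.

Let $n\ge1$. By lemma \ref{lem:f}, we may apply lemma \ref{lem:almost} to $W=(Y,Z_k)$, and the resulting constants $\kappa_k$ tend to zero. The variable $A_n^{U_k}(s,ts)$ is a function of $O^*(s,ts)$. The state of $\{e,s\}$ is independent of all the variables in lemma \ref{lem:almost}. Under the second law of that lemma, and given $Y_e$, the variable $A^{U_k}_{n+1}(e,s)$ therefore equals $*$ with probability $1-p$. It equals $(a_t)_{t\ne s^{-1}}$ with conditional probability vector
$$p\,P^s\prod_{t\ne s^{-1}}\Pr\big(A^{U_k}_n(e,t)=a_t\,\big|\,Y_e=\cdot\,\big).$$
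By (\ref{eq:channel}), its channel is then $(\sD\lambda^{k,n})_s$. So $d(\lambda^{k,n+1},\sD\lambda^{k,n})\le\sqrt{4r\kappa_k}$ for all $n\ge1$.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

\subsection{Linear algebra}

Let $D$ be a finite set and let $M^s$ $(s\in S)$ be linear maps of $\R^D$. A family of subspaces $R_s\subset\R^D$ is {\bf closed} under $(M^s)$ if each $R_s$ contains $\one$ and
$$M^s\prod_{t\ne s^{-1}}x_t\in R_s\qquad\text{whenever }x_t\in R_t\text{ for all }t\ne s^{-1}.$$

\begin{lem}\label{lem:algebra}
If the maps $M^s$ are invertible and $(R_s)$ is closed, then all $R_s$ equal one subalgebra $R$ of $\R^D$, and $M^sR=R$ for all $s$.
\end{lem}

\begin{proof}
Taking all factors but one equal to $\one$ gives $M^sR_t\subset R_s$ for $t\ne s^{-1}$. The case $t=s$ shows $M^sR_s=R_s$. So $R_t\subset R_s$ whenever $t\ne s^{-1}$. Since $r\ge2$, all these spaces are equal to one space $R$. Taking two nontrivial factors gives $xy\in(M^s)^{-1}R=R$ for $x,y\in R$.
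\end{proof}

A unital subalgebra of $\R^K$ consists of the functions that are constant on the atoms of a partition of $K$. It is invariant under every $P^s$ exactly when this partition defines a quotient of $\bP$.

Apply the identity $\tau^1=\sB\tau^1$ to the test functions $|\langle b,\cdot\rangle|$. It shows that $V_s(1)$ is spanned by the vectors $P^s\prod_{t\ne s^{-1}}x_t$ with $x_t\in V_t(1)$. So $(V_s(1))$ is closed under $(P^s)$. If $\bP$ is invertible, lemma \ref{lem:algebra} shows that this family defines a quotient of $\bP$. We call it the {\bf core} of $\bP$.

\begin{lem}\label{lem:ordered}
An ordered system is invertible and is its own core. A simple supercritical system is ordered.
\end{lem}

\begin{proof}
If $\bP$ is ordered then $V_s(1)=\R^K$, and $V_s(1)$ lies in the range of $P^s$. This gives the first statement.

Let $\bP$ be simple and let $\bP_\theta$ be reconstructible, where $0<\theta<1$. The matrices $N_\theta P^s$ are invertible. So the spaces $V_s(\theta)$ all equal one unital subalgebra $V\ne\R\one$. It is invariant under each $N_\theta P^s$, and hence under each $P^s$. By simplicity, $V=\R^K$.
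\end{proof}

\begin{defn}
Let $\bQ=(\pi',\{Q^s\})$ be a system on $L$. A {\bf correspondence} between $\bP$ and $\bQ$ is a family of subspaces $R_s\subset\R^K\oplus\R^L=\R^{K\sqcup L}$ that is closed under $(P^s\oplus Q^s)$ and satisfies $\sum_i\pi_ix_i=\sum_j\pi'_jy_j$ for all $(x,y)\in R_s$.
\end{defn}

\begin{lem}\label{lem:corr}
Let $(R_s)$ be a correspondence between invertible systems $\bP$ and $\bQ$. Then $\bP$ and $\bQ$ have a common quotient, with maps $\rho:K\to\bar K$ and $\rho':L\to\bar K$, such that $R_s=\{(z\circ\rho,z\circ\rho'):z\in\R^{\bar K}\}$ for all $s$.
\end{lem}

\begin{proof}
By lemma \ref{lem:algebra}, the $R_s$ equal one invariant subalgebra $R$. Let $\bar K$ be its set of atoms. Each atom $D$ satisfies $\pi(D\cap K)=\pi'(D\cap L)$, so it meets both $K$ and $L$. Let $\rho$ and $\rho'$ send a state to its atom. The restrictions of the maps $P^s\oplus Q^s$ to $R\cong\R^{\bar K}$ are the matrices of the common quotient.
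\end{proof}

\subsection{The rigidity theorem}

\begin{thm}\label{thm:core}
Let $\bP$ be noncritical and let $\bQ$ be stably conjugate to $\bP$.
\begin{enumerate}
\item If $\bP$ and $\bQ$ are invertible then the core of $\bP$ is a quotient of $\bQ$.
\item If $\bP$ is ordered then every $Q^s$ has rank at least $|K|$.
\end{enumerate}
In particular, stably conjugate ordered systems are relabelings of each other.
\end{thm}

\begin{proof}
We may assume that one action is generated both by $(Y,\xi)$ and by $(X,\xi')$. Here $Y$ and $X$ are the chains of $\bP$ and $\bQ$, the processes $\xi,\xi'$ are i.i.d., $\xi$ is independent of $Y$, and $\xi'$ is independent of $X$.

Since $(X,\xi')$ generates, there are $K$-valued processes $Z_k$ and radii $r_k$ such that $\Pr((Z_k)_e\ne Y_e)\to0$ and $(Z_k)_g$ is a function of $(X,\xi')$ on $D_{r_k}(g)$. Choose $\theta,p$ as in proposition \ref{prop:stable}, and take an independent $p$-percolation.

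Call a uniformly bounded sequence $(h_k)$ of real random variables an {\bf $s$-sequence} if, for every $k$, both of the following hold.
\begin{itemize}
\item[(a)] $h_k$ is a function of the variable $O^*(e,s)$ formed from $W=(Y,Z_k)$.
\item[(b)] $h_k$ is a function of $(X,\xi')$ on $B_s$ and the percolation on $B_s\cup\{e\}$.
\end{itemize}
Fix a nonprincipal ultrafilter on the indices $k$. Let $R_s$ be the set of ultralimits
$$\lim_k\big(\E[h_k|Y_e],\ \E[h_k|X_e]\big)\in\R^K\oplus\R^L$$
over all $s$-sequences. It is a subspace containing $\one$.

\medskip
\noindent{\bf Claim 1.} $(R_s)$ is a correspondence.

Both components of the ultralimit have mean $\lim_k\E h_k$. To prove that the family is closed, fix $s$ and take a $t$-sequence $(h^t_k)$ for each $t\ne s^{-1}$. Let $\tilde h^t_k$ be the translate of $h^t_k$ from the edge $(e,t)$ to the edge $(s,ts)$. Set
$$h_k=p^{-1}\,1_{\{\{e,s\}\text{ is open}\}}\prod_{t\ne s^{-1}}\tilde h^t_k.$$
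This is an $s$-sequence. By (b) and the Markov property of $X$,
$$\E[h_k|X_e]=Q^s\prod_{t\ne s^{-1}}\E[h^t_k|X_e].$$
By (a) and lemmas \ref{lem:almost} and \ref{lem:f},
$$\E[h_k|Y_e]=P^s\prod_{t\ne s^{-1}}\E[h^t_k|Y_e]+o(1).$$
Taking ultralimits proves the claim.

\medskip
\noindent{\bf Claim 2.} The projection of $R_s$ to $\R^K$ contains $V_s(1)$.

Let $n_k=r_k+k$ and $\ell_k=\ell(A^{Z_k}_{n_k}(e,s))$. The ball of radius $r_k$ about a vertex of level $n_k$ of $B_s$ lies inside $B_s$. So $h_k=\langle b,\ell_k\rangle$ is an $s$-sequence for every $b\in\R^K$. Let $\lambda_s$ be the ultralimit of the laws of $\ell_k$. By (\ref{eq:bayes}), $\lim_k\E[h_k|Y_e]=M_{\lambda_s}b$. By proposition \ref{prop:copy}, $\lambda_s\succeq\tau^\theta_s$. So the range of $M_{\lambda_s}$ contains $V_s(\theta)=V_s(1)$. This proves the claim.

\medskip
If both systems are invertible, lemma \ref{lem:corr} provides a common quotient. By claim 2, the core of $\bP$ is a quotient of that common quotient. This proves the first item.

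Now let $\bP$ be ordered, so that every $R_s$ projects onto $\R^K$. Given $s$, choose $t\ne s$ and $u\in S$ with $u^{-1}\notin\{s,t\}$. If $(x,y)\in R_s$ and $(x',y')\in R_t$ then $(P^u(xx'),Q^u(yy'))\in R_u$. Comparing means gives
$$\sum_i\pi_ix_ix'_i=\sum_j\pi'_jy_jy'_j.$$
Since $x'$ is arbitrary, $y=0$ forces $x=0$. So the projection of $R_s$ to $\R^L$ has dimension at least $|K|$. It lies in the range of $Q^s$, because (b) implies $\E[h_k|X_e]=Q^s\E[h_k|X_s]$. This proves the second item.

Finally, if both systems are ordered then each is a quotient of the other, by lemma \ref{lem:ordered} and the first item.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Clearly (3) implies (1) and (1) implies (2). Assume (2). By lemma \ref{lem:ordered}, $\bP$ is ordered. If $\bQ$ has at most $|K|$ states then it is invertible, by the second item of theorem \ref{thm:core}. So $\bQ$ is invertible under either hypothesis, and the first item shows that $\bP$ is a quotient of $\bQ$. Since $\bP$ is reconstructible, $|K|\ge2$. Either hypothesis on $\bQ$ now forces the quotient map to be bijective.
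\end{proof}

\section{Invariance of the tails}\label{sec:tail}

For adjacent $u$ and $v=su$, let $m(u,v)$ and $m^{(n)}(u,v)$ denote the translates of $m_s$ and $m^{(n)}_s$ to the edge $(u,v)$.

\begin{lem}\label{lem:generate}
If $B=B_s$ or $B=G$, then $\cT_Y(B)$ is generated by the messages $m(u,v)$ with $B(u,v)\subset B$.
\end{lem}

\begin{proof}
These messages are $\cT_Y(B)$-measurable. Conversely, fix $n\ge1$ and $y\in K^{D_n(e)}$. For $N>n$, Bayes' rule gives
$$\Pr\big(Y_{D_n(e)}=y\,\big|\,Y_g:g\in B,\ |g|\ge N\big)=\frac{\Pr(Y_{D_n(e)}=y)}{c_N}\prod_{(u,v)}m^{(N-n)}(u,v)_{y_u}.$$
The product is over adjacent $u,v\in B$ with $|u|=n$ and $|v|=n+1$.

The normalizing factor $c_N$ is the density of the law of $Y$ on $\{g\in B:|g|=N\}$ with respect to the product of its marginals on the branches $B(u,v)$. So $\Pr(c_N<\delta)\le\delta$ for all $\delta>0$, and $\lim_Nc_N>0$ almost surely.

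Letting $N\to\infty$ shows that $\Pr(Y_{D_n(e)}=y\,|\,\cT_Y(B))$ is a function of the messages. Since cylinder functions are dense in $L^2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:tail}]
By translation and lemma \ref{lem:generate}, it suffices to show that each $m_s$ is $\cT_X(B_s)$-measurable.

Choose $K$-valued processes $Z_k$ with $\Pr((Z_k)_e\ne Y_e)\to0$ such that $(Z_k)_g$ is a function of $X$ on $D_{r_k}(g)$. Let $n_k=r_k+k$. Choose $\theta<p<1$ with $V_s(\theta)=V_s(1)$ for all $s$.

Let $\ell^Y_k$, $\ell^Z_k$ and $\ell^W_k$ be the $S$-tuples $(\ell(A^U_{n_k}(e,s)))_s$ for $U=Y$, $U=Z_k$ and $U=(Y,Z_k)$ respectively. Give such tuples the norm $\|x\|_2^2=\sum_s\E\|x_s\|^2$. By proposition \ref{prop:copy} and lemma \ref{lem:order}, all three squared norms lie between $J(\theta)-o(1)$ and $J(1)+o(1)$. Also $m^{(n_k)}\to m$ in this norm, and $\|m\|^2_2=J(1)$.

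Coordinatewise, $\ell^Y_k$ and $\ell^Z_k$ are conditional expectations of $\ell^W_k$. Since the percolation is independent of $Y$, the tuple $\ell^Y_k$ is also a conditional expectation of $m^{(n_k)}$. Three applications of Pythagoras' theorem give
$$\limsup_{k\to\infty}\|\ell^Z_k-m\|_2\le3\sqrt{J(1)-J(\theta)}.$$

Averaging over the percolation is a contraction that fixes $m$. It turns the $s$-coordinate of $\ell^Z_k$ into a function of $(X_g:g\in B_s,\ |g|\ge k)$. So, for every $N$, the $L^2$-distance from $m_s$ to the functions of $(X_g:g\in B_s,\ |g|\ge N)$ is at most $3\sqrt{J(1)-J(\theta)}$. By regularity, this bound tends to zero as $\theta\to1$.
\end{proof}

\begin{cor}
Every conjugacy between the chains of two regular ordered systems agrees with a relabeling on the tail $\sigma$-algebra.
\end{cor}

\begin{proof}
Use the conjugacy to place the two chains $Y$ and $X$ in one action. By theorem \ref{thm:tail}, $\cT_Y(B_s)=\cT_X(B_s)$. Let $R_s$ consist of the pairs $(\E[h|Y_e],\E[h|X_e])$, where $h$ is bounded and measurable for this $\sigma$-algebra. The two Markov properties show that $(R_s)$ is a correspondence. By (\ref{eq:bayes}), it projects onto both summands. So the maps $\rho,\rho'$ of lemma \ref{lem:corr} are bijections.

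After relabeling, the two systems are equal and $\E[h|Y_e]=\E[h|X_e]$ for all such $h$. By (\ref{eq:bayes}), the messages of $Y$ and $X$ coincide almost surely. Now apply lemma \ref{lem:generate}.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Open sets of ordered systems}

\begin{lem}\label{lem:open}
Among the systems with a given $\pi$, the ordered ones form a nonempty open set.
\end{lem}

\begin{proof}
Let $\bP$ be ordered, and take $\theta,p,\sigma,\cU$ as in the proof of proposition \ref{prop:stable}. By claim 1 of that proof, $\sE_p\sB\tau^\theta\in\cU$. So $\sE_p\tilde\sB\tau^\theta\in\cU$ whenever $\tilde\sB$ is the operator of a system $\tilde\bP$ close enough to $\bP$. Since $V_s=\R^K$, claim 2 of that proof gives
$$\sN_\sigma\tilde\sB\tau^\theta\succeq\sN_\sigma\sE_p\tilde\sB\tau^\theta\succeq\tau^\theta.$$
By induction, $(\sN_\sigma\tilde\sB)^n\iota\succeq\tau^\theta$ for all $n$. So the messages of $\tilde\bP_\sigma$ span $\R^K$, and $\tilde\bP$ is ordered.

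For an example, let every $P^s$ be the identity. Choose $\theta<1$ with $(2r-1)\theta^2>1$ and let $Y$ be the chain of $\bP_\theta$. Given $b\perp\one$, set
$$h_n=(2r-1)^{1-n}\theta^{-n}\sum_{v\in B_s,\ |v|=n}b_{Y_v}.$$
Then $\E[h_n|Y_e]=b$. Also $\E[b_{Y_u}b_{Y_v}]=\theta^{\,\mathrm{dist}(u,v)}\|b\|^2$, so the $h_n$ are bounded in $L^2$. This is the Kesten--Stigum computation [KS66]. A weak limit point $h$ is $\cT_Y(B_s)$-measurable, and so $b=\E[h\,m_s]\in V_s(\theta)$.
\end{proof}

In particular, by Fubini's theorem, the reconstructible systems have positive measure for every $q\ge2$.

\subsection{Generic chains}

\begin{proof}[Proof of corollary \ref{cor:generic}]
Non-invertibility is a nontrivial polynomial condition on the joint laws. So is the condition that a given partition, with a nontrivial atom and at least two atoms, defines a quotient. To see that it is nontrivial, let $i\ne j$ lie in one atom and let $j'$ lie in another. Take $\pi$ uniform and let every $P^s$ be the transposition of $j$ and $j'$. Hence almost every system is simple.

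Now use the coordinates $\pi$ and $(\pi_iP^s_{ij}-\pi_i\pi_j)_{s\in S_+}$. This smooth change of variables preserves null sets. Passing to $\bP_\theta$ multiplies the second coordinate by $\theta$. On each resulting ray, at most one system is reconstructible without being supercritical, and at most countably many systems are not regular.

Both exceptional sets are Borel. Indeed, $J(1)$ is a pointwise limit of continuous functions of $\bP$, and $\bP$ is reconstructible exactly when $J(1)>2r$. By polar coordinates, both sets are null. Now apply theorem \ref{thm:main}.
\end{proof}

\subsection{Potts chains}

The Potts system with parameters $(q,\eta)$ has uniform $\pi$ and $P^s_{ij}=\eta1_{i=j}+(1-\eta)/q$. The case $q=2$ is the Ising chain, and $\eta=-1/(q-1)$ gives uniform proper colorings.

A supercritical Potts system is ordered. Indeed, $V_s(\theta)$ does not depend on $s$ and is invariant under all permutations of the states, so it is $\R\one$ or $\R^K$. By theorem \ref{thm:core}, the pair $(q,\eta)$ is a complete invariant for stable conjugacy of supercritical Potts chains.

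\begin{proof}[Proof of corollary \ref{cor:continuum}]
Choose $\eta$ with $1/(2r-1)<\eta<1/r$. Mossel [Mo01] proved that if $b\eta'>1$, then the Potts chain $(q,\eta')$ on the $b$-ary tree is reconstructible for all large $q$. Apply this with $b=2r-1$ and $\eta'$ slightly smaller than $\eta$. It follows that the Potts system $(q,\eta)$ is ordered for some $q$.

By convexity of mutual information in the transition matrix, $I(Y_e;Y_s)\le\eta\log q$. So $f(Y)\ge(1-r\eta)\log q>0$. Also $(2r-1)\eta^2<1$. Choose $\gamma>\eta$ with $(2r-1)\gamma^2<1$. By lemma \ref{lem:open}, among the systems with uniform $\pi$ there is a ball about this one in which every system is ordered, has $f>0$, and satisfies $\|P^sx\|\le\gamma\|x\|$ for $x\perp\one$.

For each such chain, the matrix coefficients of mean-zero cylinder functions are $O(\gamma^{|g|})$. So the chain is mixing. These coefficients are also square-summable, so the Koopman representation on mean-zero functions embeds in $\ell^2(G)^{\oplus\infty}$. It also contains $\ell^2(G)^{\oplus\infty}$, because every mixing Markov chain over $G$ factors onto a nontrivial Bernoulli shift [Bo20, theorem 7.7 of the arXiv version]. Hence it is isomorphic to $\ell^2(G)^{\oplus\infty}$, as it is for a Bernoulli shift.

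The ball has dimension $r(q-1)^2\ge2$, and $f=F$ is continuous on it. So some level set of $f$ has the cardinality of the continuum. Its value is positive, and hence is the $f$-invariant of a Bernoulli shift. By theorem \ref{thm:core}, each conjugacy class meets this level set in at most $q!$ points.
\end{proof}

\end{document}
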